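# The sharp threshold for smooth lattice coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** A lattice $L$ of covolume one and a convex body $K\subset\mathbb R^n$ give an $\varepsilon$-smooth covering if every translate of $K$ contains $(1\pm\varepsilon)\operatorname{vol}(K)$ points of $L$. For every convex body, we determine asymptotically the volume at which a Haar–Siegel random lattice acquires this property. It equals
$$\frac{-\log\left(\operatorname{vol}(K)^{n-1}\operatorname{vol}(\Pi^*K)\right)}{(1+\varepsilon)\log(1+\varepsilon)-\varepsilon},$$
where $\Pi^*K$ is the polar projection body. The numerator ranges from about $\frac12n\log n$ for ellipsoids to about $n\log n$ for simplices. This replaces the upper bounds $O(n^3)$ of Ordentlich, Regev and Weiss and $O(n^2)$ of Lund by matching upper and lower bounds.

## 1. Introduction

Let $\mu_n$ be the Haar–Siegel probability measure on lattices of covolume one in $\mathbb R^n$. Following [ORW], the *covering smoothness* of a lattice $L$ with respect to a convex body $K$ is
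$$\eta(K,L)=\sup_{x\in\mathbb R^n}\left|\frac{\#(L\cap(K+x))}{\operatorname{vol}(K)/\operatorname{covol}(L)}-1\right|.$$
Ordentlich, Regev and Weiss [ORW, Theorem 1.2] proved that $\mu_n(\eta(K,L)\ge\varepsilon)<\delta$ once $\operatorname{vol}(K)\ge C(\varepsilon\delta)^{-6.5}n^3$. Lund [Lu] lowered this to $C\varepsilon^{-4}\delta^{-1}n^2$. He also showed that hashing bounds for arbitrary sets cannot go below $n^2$ in their reduction.

We find the exact threshold. It depends on the body through a classical affine invariant.

**Definition 1.1.** Let $D_K=\operatorname{vol}(K)\,\Pi^*K$ be the unit ball of the norm
$$\|z\|_{\Pi K}=|z|\operatorname{vol}_{n-1}(K|z^\perp)/\operatorname{vol}(K),$$
where $K|z^\perp$ denotes orthogonal projection. Put
$$H(K)=\log\frac{\operatorname{vol}(K)}{\operatorname{vol}(D_K)},\qquad I(s)=(1+s)\log(1+s)-s .$$

**Theorem 1.2.** For every $\gamma\in(0,\frac12)$ there are $c>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $K\subset\mathbb R^n$ be any convex body, let $n^{-c}\le\varepsilon\le1$, and let $L\sim\mu_n$.

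1. If $\operatorname{vol}(K)\ge(1+\gamma)H(K)/I(\varepsilon)$, then $\Pr(\eta(K,L)\ge\varepsilon)\le e^{-n^{1/200}}$.
2. If $\operatorname{vol}(K)\le(1-\gamma)H(K)/I(\varepsilon)$, then $\Pr(\eta(K,L)\le\varepsilon)\le e^{-n^{1/200}}$.

Smoothness is not monotone under dilation, so [ORW] also consider
$$\Phi_{K,L}(\varepsilon)=\sup\{\operatorname{vol}(tK):\eta(tK,L)>\varepsilon\}.$$
They show that it is $O(n^3)$ for a typical lattice. We obtain its asymptotic value.

**Theorem 1.3.** In the setting of Theorem 1.2, after adjusting $c$ and $n_0$,
$$\Pr\left(\left|\frac{I(\varepsilon)\,\Phi_{K,L}(\varepsilon)}{H(K)}-1\right|>\gamma\right)\le e^{-n^{1/300}}.$$

### 1.1. Dependence on the body

The inequalities of Petty [Pe] and Zhang [Zh] say that $H$ is minimized by ellipsoids and maximized by simplices. They give
$$\tfrac12n\log n-O(n)\le H(K)\le n\log n .$$
For the product of a $k$-dimensional ball and an $(n-k)$-dimensional cube, $H=(1-\frac k{2n})n\log n+O(n)$. Thus every intermediate constant occurs.

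Since $I(\varepsilon)\ge\varepsilon^2/2.6$, for fixed $\varepsilon$ and large $n$ most lattices are $\varepsilon$-smooth at density $3\varepsilon^{-2}n\log n$. This is below the density of the non-lattice coverings of [ORW, Theorem 1.7].

### 1.2. Related work

For ordinary lattice coverings, the bound $O(n^2)$ of [ORW22] was improved by Li and Liu [LL], and then to $O(n\log n)$ in [OA1]. By [OA2], some bodies need density of order $n\log n$ even for translative coverings. For those bodies and fixed $\varepsilon$, no choice of lattice improves the order in Theorem 1.2.

For periodic coverings with independent random centres, Bukh, Gao, Liu, Pikhurko and Sun [BGLPS] found the constants $\frac12$ and $1$ for the ball and the cube. Klartag [Kl2] proved a Poisson approximation for random lattices in sets of volume at most $cn$. Our problem involves larger sets and events of probability $n^{-\Theta(n)}$.

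We do not determine the threshold for $\varepsilon<n^{-c}$, nor the least density attained by the best lattice for a given body.

## 2. Techniques and Notation

The heuristic is that a translation by an element of $D_K$ changes $K$ only moderately, so $\mathbb R^n/L$ holds about $e^{H(K)}$ essentially different translates. A Poisson variable of mean $V$ exceeds $(1+\varepsilon)V$ with probability about $e^{-VI(\varepsilon)}$. The difficulty is that mean value formulas give independence for only $n$ lattice points, while $V\gg n$.

We move the lattice by small random shears. We use $n$-wise independence to show that the motions of different points are almost uncorrelated. Sums over the lattice then evolve as they would for independent particles under a heat flow. At the end of the flow the test function is so diffuse that the method of [DD] and [ORW] applies.

Random shears along a splitting of $\mathbb R^n$ go back to Rogers [Ro3], and Brownian deformations were used for packings by Klartag [Kl1]. Our lower bound is a free energy interpolation of the kind familiar from spin glasses.

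**Parameters.** Fix a small $\alpha>0$ and put
$$\omega=n^\alpha,\quad A=\omega^8,\quad J=n/\omega^2,\quad d=\lceil\omega^{70}\rceil,\quad h=n^{-1/100}.$$
Exponents written $O(1)$ are absolute, and $\alpha$ is so small that every $\omega^{O(1)}$ below is at most $n^{10^{-4}}$. The dimension is large in terms of all fixed parameters. In the proofs, $C$ and $c$ denote positive absolute constants. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm and $\|\cdot\|$ is the operator norm. We write
$$\operatorname{osc}_rf(y)=\sup_{|z|\le r}|f(y+z)-f(y)|,$$
$$U^\pm(W,t)=\{u:\operatorname{vol}(W\cap(u\pm W))\ge e^{-t}\}.$$
If $W$ is convex, so is $U^\pm(W,t)$, by the Brunn–Minkowski inequality.

**Affine lattices.** Let $m_L$ be the uniform measure on $\mathbb R^n/L$. Let $\nu$ be the law of $\Lambda=L+x$, where $L\sim\mu_n$ and $x\sim m_L$. We measure exceptional sets by
$$\nu^*(\mathcal N)=\mathbb E_L\min\{1,\ e^{n\log^2n}\,m_L(\mathcal N)\}.$$
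This is subadditive and $\mathrm{SL}_n(\mathbb R)$-invariant. For a random $g\in \mathrm{SL}_n(\mathbb R)$,
$$\nu^*\{\Lambda:\Pr(g\Lambda\in\mathcal N)\ge\delta\}\le2\nu^*(\mathcal N)/\delta.\tag{1}$$
To see this, fix $L$. Either the event $m_{gL}(\mathcal N)>e^{-n\log^2n}$ has probability at least $\delta/2$, or we discard it and apply Markov's inequality in $x$.

**Quoted results.** Besides the Rogers–Shephard inequality $\operatorname{vol}(B-B)\le4^n\operatorname{vol}(B)$, we use the following.

**(F1)** [Si, Ro1] For $k\le n$ and $f\ge0$, the $\nu$-mean of the sum of $f$ over affinely independent $k$-tuples in $\Lambda$ is $\int f$. Equivalently, one may sum over a point of $\Lambda$ and $k-1$ linearly independent vectors of $L$.

**(F2)** [Ro2] Let $Q$ be a Borel set of volume $v$, disjoint from $-Q$, and let $k\le\sqrt n/10$. The $k$th moment of $\#(L\cap Q)$ differs from that of a Poisson variable of mean $v$ by at most $e^{-n/10}(2v+1)^k$.

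**(F3)** [DD, Furstenberg lemma] Suppose that a fraction $\beta$ of the planes through $0$ in $\mathbb F_p^n$ have a translate containing at least $\theta p^2$ points of a set $E$. Then $E$ has density at least $\beta\theta^n(1+1/p)^{-n}$.

**(F4)** Let $X$ be an isotropic, compactly supported, log-concave vector in $\mathbb R^n$. For $t\le1$ we have $\Pr(||X|-\sqrt n|\ge t\sqrt n)\le Ce^{-ct^3\sqrt n}$ [GM]. Stochastic localization realizes $X$ as $\int_0^\infty A_t\,dB_t$, where $B_t$ is Brownian motion and $0\preceq A_t\preceq \mathrm{Id}/t$. By [KL, Theorem 61],
$$\Pr(\exists s\le t:\|A_s\|\ge2)\le e^{-1/(Ct)}\qquad\text{for } t\le1/(C\log^2n).$$

**(F5)** The sharp Young inequality [Be] gives, for $k\ge2$,
$$\int\operatorname{vol}(W\cap(u\pm W))^k\,du\le(C/k)^{n/2}\operatorname{vol}(W)^{k+1}.$$

Call a convex body *normalized* if it has barycentre $0$ and covariance $\sigma^2\mathrm{Id}$ for some $\sigma$. It then lies between the balls of radii $\sigma$ and $(n+1)\sigma$ about $0$ [KLS]. If its volume is in $[1,e^n]$, then $c\le\sigma\le C\sqrt n$.

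## 3. Proofs of Main Results

### 3.1. Overlaps

We use the standard bounds
$$1-\|z\|_{\Pi B}\le\frac{\operatorname{vol}(B\cap(B+z))}{\operatorname{vol}(B)}\le e^{-\|z\|_{\Pi B}}.\tag{2}$$
Integration over lines parallel to $z$ gives the first, and shows that it is exact to first order at $0$. The second then follows from log-concavity.

**Lemma 3.1.** Let $t\ge2$, let $B$ be a convex body with $1\le\operatorname{vol}(B)\le e^t$, and let $W$ be covered by $e^t$ translates of $B$. Then
$$\operatorname{vol}U^\pm(W,t)\le e^{8t}(9t)^ne^{-H(B)}.$$

*Proof.* Put $\delta=e^{-4t}$. The set $U^\pm(W,t)$ is covered by $e^{2t}$ translates of
$$E^\pm=\{u:\operatorname{vol}(B\cap(u\pm B))\ge\delta\operatorname{vol}(B)\}.$$
By (2), $E^+\subset4tD_B$. Given $\lceil2/\delta\rceil$ points $u_i\in E^-$, Cauchy–Schwarz shows that two of the sets $B\cap(u_i-B)$ share volume at least $\delta^2\operatorname{vol}(B)/2$. For these two, (2) gives $\|u_i-u_j\|_{\Pi B}\le9t$. Hence $2/\delta$ translates of $9tD_B$ cover $E^-$. ∎

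### 3.2. Diffuse functions

The next lemma follows the argument of [DD] and [ORW]. Using (F2) in place of a second moment makes the failure probability very small.

**Lemma 3.2.** Fix $a\ge2$ and put $\rho=n^{-a}$. Let $0\le f\le\rho^2n^{-20}$ be supported in a convex body $B$ of volume at most $e^{3n}$. Assume $\int f\le n^{1.1}$ and $\int\operatorname{osc}_\rho f\le1$. Then, with $\mu_n$-probability at least $1-e^{-\sqrt n}$,
$$\sup_x\Big|\sum_{L+x}f-\int f\Big|\le8 .$$

*Proof.* Choose a prime $p\in[n^2/\rho,2n^2/\rho]$, so that $p^2\|f\|_\infty\le4n^{-16}$. Let $L'\subset L$ be a uniform sublattice with $L/L'\cong\mathbb F_p^2$. The invariant probability measure on such pairs is unique. Hence $p^{-2/n}L'\sim\mu_n$, and given $L'$, the plane $L/L'$ is uniform in $p^{-1}L'/L'$.

Outside an event of probability $2e^{-n}$, two things hold. The Euclidean covering radius of $L'$ is at most $n^2$, by [ORW, Proposition 3.6]. Also $pL\cap(B-B)=\{0\}$, by Siegel's formula.

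Let $f^+$ and $f^-$ be the supremum and infimum of $f$ over balls of radius $\rho$. Call $L'+y$ *unbalanced* if $|p^2\sum_{L'+y}f^\pm-\int f^\pm|\ge3$ for some sign.

Let $k$ be the largest even integer below $\sqrt n/10$. Apply (F2) to distant translates of a bounded set $Q$ of volume $v$, and average over the translates. This gives
$$\|\#(\Lambda\cap Q)-v\|_{L^k(\nu)}\le C\big(\sqrt{kv}+k+e^{-\sqrt n}v\big).$$
Integrating over the level sets of $f^\pm$, we see that $p^2\sum_{L'+y}f^\pm-\int f^\pm$ has $L^k$ norm at most $n^{-5}$. So a uniform translate of $L'$ is unbalanced with probability at most $e^{-2\sqrt n}$.

Now suppose that $v=\sum_{L+x}f$ differs from $\int f$ by more than $8$. The points of $(L+x)\cap B$ are distinct modulo $pL$. Thus, for a random $L'$ and a random coset $\Lambda'\subset L+x$, the variable $p^2\sum_{\Lambda'}f$ has mean $v$ and variance at most $4n^{-16}v$.

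By the Chebyshev and Markov inequalities, for at least half of the $L'$, a fraction at least $1-1/n$ of these cosets satisfy $|p^2\sum_{\Lambda'}f-\int f|\ge4$. They are unbalanced after any shift of length at most $\rho$. Such a shift moves $x$ into any prescribed $x_0+p^{-1}L'$.

Apply (F3) to the unbalanced elements of $(x_0+p^{-1}L')/L'$, and average over $L'$ and $x_0$. The failure probability is at most $8e^{-2\sqrt n}+Ce^{-n}$. ∎

### 3.3. Affine independence of lattice points

**Proposition 3.3.** Let $K'\subset W$ be convex, with $\operatorname{vol}(K')\le e^{2\omega}$ and $1\le\operatorname{vol}(W)\le e^{n/\log n}$. There is a set $U$ of volume at most $e^{-n}$ such that, for $L$ outside a set of measure $e^{-n}$, every translate $\Lambda$ of $L$ has the following properties.

(a) $\Lambda+\Lambda$ has at most one point in $U$. Call distinct $y,y'\in\Lambda$ *partners* if $y+y'\in U$.

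(b) Suppose $S\subset\Lambda\cap W$ lies in the union of two translates of $K'$, has at most $J$ points, and contains no pair of partners. Then $S$ becomes affinely independent after deleting at most $n^{0.1}$ points.

*Proof.* Enlarging $K'$, assume $\operatorname{vol}(K')\ge1$. Place the origin so that $\operatorname{vol}(W\cap-W)\ge2^{-n}$. Put $W'=(1+1/\log n)W$ and $W''=(1+2/\log n)W$.

By (F5) with a large constant $k$, there is an absolute $c_0>0$ such that $U=U^-(W'',c_0n)$ and $U^+(W',c_0n)$ have volume at most $20^{-n}$. At the cost of probability $2\cdot5^{-n}$, assume that $L$ has no nonzero point in $U-U$ or in $U^+(W',c_0n)$. This gives (a).

Since $U^+(W',c_0n)\supset c(W'-W')$, a packing argument shows that a sublattice of rank $i$ has at most $C^i$ points in any translate of $2(W'-W')$.

*Step 1: the cost of a sequence.* Let $S$ be a finite family in a free abelian group $\Gamma$, and let $y_0,\dots,y_r\in S$ be linearly independent. Let $\Gamma_i$ consist of the elements of $\Gamma$ in the rational span of $y_0,\dots,y_i$. Let $a_i$ be the absolute value of the image of $y_i$ in $\Gamma_i/\Gamma_{i-1}\cong\mathbb Z$. The *cost* of step $i$ is

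- $\log_2a_i$, if $a_i\ge2$;
- $1$, if $a_i=1$ and another member of $S\cap\Gamma_i$ has image $\pm1$;
- $0$, otherwise.

For $S\subset\Lambda$, identify $y$ with $(y,1)$ in the group generated by $\Lambda\times\{1\}$. We claim that, outside a set of lattices of measure $ne^{-2n}$, every sequence in every $S$ as in (b) has
$$\text{total cost}\le C\log(r+\log n).\tag{3}$$

First fix $Q\subset W'$ of volume at most $v$, where $v\ge1$. Consider sets $S\subset\Lambda\cap Q$ in which no two distinct points have their sum in $U^-(W',c_0n)$. Write
$$y_i-y_0=a_iv_i+\sum_{j<i}b_{ij}v_j,\qquad0\le b_{ij}<a_i,$$
where $v_1,\dots,v_i$ is a basis of a primitive sublattice $L_i$. Weight each sequence by $e^{c_1n\cdot\text{cost}}$, with $c_1>0$ small. Apply (F1) and integrate $v_r,\dots,v_1$ in turn.

A step of cost $0$ contributes at most $v$. The steps with $a_i\ge2$ contribute at most $v\sum_{a\ge2}a^{i-n+2c_1n}\le v$.

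In the remaining case the other point is $y_i+z$ with $z\neq0$, or $2y_0+z-y_i$, where $z\in L_{i-1}$. There are at most $2C^i$ choices. Each confines $y_i$ to a set of volume at most $e^{-c_0n}$, so this case contributes at most $1$.

Hence a sequence of cost at least $b$ exists with probability at most $(3v)^{r+1}e^{-c_1nb}$.

To treat all translates, put $\delta=1/(r+\log n)$. Suppose $S\subset(K'+t_1)\cup(K'+t_2)$ is as in (b), with both translates meeting $W$. For $z\in\delta(W\cap-W)$ and $z_1,z_2\in\delta K'$, the set $S+z$ is of the kind just considered, with
$$Q=W'\cap\bigcup_{j=1,2}\big((1+\delta)K'+t_j+z-z_j\big).$$
Here we used $U^-(W',c_0n)-2z\subset U$.

The resulting triples $(\Lambda+z,\ t_1+z-z_1,\ t_2+z-z_2)$ have measure at least $(\delta^3/2)^n$ in $(\mathbb R^n/L)\times(W'-W')^2$. By Fubini's theorem, the lattices admitting a sequence of cost at least $b$ have measure at most
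$$(C/\delta)^{3n}\big(6e^{\delta n+2\omega}\big)^{r+1}e^{-c_1nb}.$$
Since $r\le J$, this proves (3).

*Step 2: peeling.* Given a family $S$ of positive rank, let $E\subset S$ be a smallest support of a nonzero homomorphism $\langle S\rangle\to\mathbb Z/2$. Remove $E$ and repeat. Call a removal *trivial* if $\#E=1$ and the rank drops. We claim that if there are $N$ nontrivial removals, then $S$ contains a sequence of cost at least $N/2$.

Let $2^{\iota(S)}$ be the index of $\langle S\rangle$ in its saturation. We show by induction that some maximal independent sequence costs at least $(N+\iota(S))/2$. By minimality, $S\setminus E$ spans a hyperplane of $\langle S\rangle/2\langle S\rangle$, so the rank drops by at most one.

If the rank does not drop, then $\iota(S\setminus E)\ge\iota(S)+1$, which suffices.

If it drops, minimality shows that all members of $E$ lie outside the rational span of $S\setminus E$. Append the one whose image in the last quotient has the largest absolute value $a$. Then $\iota(S)\le\iota(S\setminus E)+\log_2a$. The new step costs at least $\log_2a$, and at least $1$ if $\#E\ge2$. This proves the claim.

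In rank at least two, averaging gives $\#E\le\frac23\#S$. So a subset of $\Lambda$ of rank $r$ has at most $3^Nr$ points. By (3), for $S$ as in (b),
$$\text{a subset of $S$ of rank $r$ has at most $(r+\log n)^C$ points.}\tag{4}$$

*Step 3: conclusion.* Put $k=\lfloor n^{c_2}\rfloor$, with $c_2>0$ small. We build a sequence, and write $\Gamma'$ for its saturated span.

As long as $S\setminus\Gamma'$ has a subset of size at most $k$ that is dependent modulo $\Gamma'$, take a minimal one. Append all but two of its members, and then the one of the last two with the larger image. This last step costs at least $1$. By (3), the process stops after at most $C\log n$ rounds. By (4), $\#(S\cap\Gamma')\le n^{0.1}/2$ if $c_2$ is small.

If (b) fails, some subfamily of $S\setminus\Gamma'$ has nullity (size minus rank) exactly $\lfloor\sqrt k\rfloor$ in $\Gamma/\Gamma'$. Peel this subfamily.

While its nullity $e$ is positive, its size $m$ exceeds $k$. The homomorphisms to $\mathbb Z/2$ form a binary code of length $m$ and codimension $e$. For $j=\lfloor2e/\log_2k\rfloor+1$ we have $\binom mj>2^e$, so the code has a nonzero word of weight at most $2j$. Each removal therefore lowers $e$ by at most $4e/\log_2k+2$. Trivial removals do not lower it.

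So there are at least $c\log^2k$ nontrivial removals. By Step 2 our sequence extends to one of cost at least $\frac c2\log^2k$, contradicting (3). ∎

Call $\Lambda$ *tame* for $(W,K')$ if $L$ lies outside the exceptional set of Proposition 3.3. A property holds for *almost all tame* $\Lambda$ if the tame $\Lambda$ violating it have $\nu$-measure at most $e^{-\omega n/4}$. In the next two statements, $Q\subset W$ is a Borel set contained in the union of two translates of $K'$.

**Corollary 3.4.** Each of the following holds for almost all tame $\Lambda$.

(a) If $\operatorname{vol}(Q)\le e^{-A}$, then $\#(\Lambda\cap Q)\le n\omega^{-7}$.

(b) If $\Lambda+\Lambda$ misses $U^-(W,A)$, then at most $n\omega^{-7}$ points of $\Lambda\cap K'$ have a partner in $K'$.

*Proof.* Let $k=\lceil n\omega^{-7}/3\rceil$. If (a) fails, Proposition 3.3 gives $k$ affinely independent points in $Q$. By (F1), this has probability at most $e^{-Ak}$.

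If (b) fails, we get affinely independent $y,y',y_1,\dots,y_k\in K'$ with $y+y'\notin U^-(W,A)$ and $y_i\in W\cap(y+y'-W)$. This has probability at most $e^{4\omega-Ak}$. ∎

### 3.4. From independence to orthogonality

**Proposition 3.5.** Let $\kappa=CA$. Let $w:Q\to[0,1]$, $\xi:Q\to\mathbb R^d$ and $\ell:Q\to\mathbb R^{n-d}$ be Borel maps satisfying
$$|\xi|\le\omega^2w,\qquad\big||\ell|^2-1\big|\le n^{-0.1},\qquad\int_Qe^{\langle v,\ell\rangle}\le e^{3\omega+\kappa|v|^2/n}\ \text{ for all }v .$$
Let $\chi$ be a $d\times(n-d)$ matrix function with $|\chi|\le4\omega^2w$, vanishing wherever $\xi\ne0$.

There is a map $\bar\ell$ with $|\bar\ell|\le n^{-0.02}$ for which the following holds for almost all tame $\Lambda$. All sums are over $\Lambda\cap Q$. Suppose $\sum w\le4\omega^2n$, and put
$$\mathrm{Err}=\omega^{47}\Big\|\sum\xi\xi^T/w\Big\|+n\omega^{-3}.$$

(a) We have
$$\Big|\sum\xi\otimes(\ell-\bar\ell)\Big|^2\le\sum|\xi|^2+\sum_{y\text{ has a partner in }Q}|\xi(y)|^2+\mathrm{Err}.$$

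(b) If $\Lambda\cap Q$ contains no pair of partners, then
$$\Big|\sum(\xi\otimes\ell+\chi)\Big|^2\ge\sum|\xi|^2-\mathrm{Err}.$$

*Proof.* Ignore points with $w=0$, and put $\zeta=\xi/(\omega^2w)$. Rounding $\zeta$ to precision $n^{-5}$ has negligible effect. So we assume that $\zeta$ takes at most $n^{Cd}$ values.

*Step 1: centring.* Let $Q'$ be a subset of a level set of $\zeta$, of volume at least $\exp(-n^{0.95})$. Put $\beta=n/(4\kappa)$, and let $z$ maximize
$$e^{-\beta|z|^2/2}\int_{Q'}e^{\beta\langle z,\ell\rangle}.$$
This expression is at most $e^{3\omega-\beta|z|^2/4}$. Comparison with its value at $0$ gives $|z|\le n^{-0.02}$. Comparison with its value at $z+v/\beta$ gives
$$\int_{Q'}e^{\beta\langle z,\ell\rangle}e^{\langle v,\ell-z\rangle}\le e^{2\kappa|v|^2/n}\int_{Q'}e^{\beta\langle z,\ell\rangle}.$$
Some slab $Q''=Q'\cap\{j\le\beta\langle z,\ell\rangle<j+1\}$ carries a fraction at least $1/(3n)$ of the last integral. Put $\bar\ell=z$ on $Q''$. Then
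$$\int_{Q''}e^{\langle v,\ell-\bar\ell\rangle}\le10n\operatorname{vol}(Q'')\,e^{2\kappa|v|^2/n}\qquad\text{for all }v.\tag{5}$$

The volume of $Q''$ is bounded below in terms of $n$. Repeating, we partition $Q$ into finitely many such pieces and a remainder $Q_0$ of volume at most $\exp(-n^{0.95}/2)$. Put $\bar\ell=0$ on $Q_0$. By (F1), we may assume that $\Lambda\cap Q_0$ has at most $n^{0.1}$ affinely independent points.

*Step 2: independent tuples.* Split at most $J$ affinely independent points of $\Lambda\cap(Q\setminus Q_0)$ into groups $S_1,S_2$. Put
$$X_i=\sum_{S_i}\zeta\otimes(\ell-\bar\ell),\quad Y_1=\sum_{S_1}\Big(\zeta\otimes\bar\ell+\frac{\chi}{\omega^2w}\Big),\quad\lambda_2=\Big\|\sum_{S_2}\zeta\zeta^T\Big\| .$$
We claim that, outside a set of $\nu$-measure $e^{-\omega n/2}$, all such tuples satisfy
$$|X_i|\le\omega^4\sqrt n,\qquad|\langle\Theta,X_2\rangle|\le\omega^5\sqrt{\lambda_2}\,|\Theta|\quad\text{for }\Theta\in\{X_1,Y_1\}.\tag{6}$$

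The expected number of split tuples is at most $e^n$. By (F1), it is enough to consider independent uniform points of prescribed pieces. For a fixed matrix $\Theta$, (5) gives
$$\mathbb Ee^{t\langle\Theta,X_i\rangle}\le(10n)^J\exp\Big(\frac{2\kappa t^2}n\sum_{S_i}|\Theta^T\zeta|^2\Big).$$
Condition on $S_1$ and apply Chernoff's bound. The second estimate in (6) fails with probability at most $e^{n-\omega n}$.

Next average over a standard Gaussian $\Theta$, with $t^2=n/(8\kappa J)$. This gives $\mathbb Ee^{t^2|X_i|^2/2}\le e^n$, and the first estimate follows with the same probability.

*Step 3: sampling.* Put $p=\omega^{-5}$. Place each $y\in\Lambda\cap Q$ in $S_1$ with probability $pw(y)$, and in $S_2$ with probability $pw(y)$. Make the two outcomes for a point mutually exclusive, and likewise the four outcomes for a pair of partners. Make all other choices independently.

The sample has at most $J$ points, except with probability $e^{-\sqrt n}$. In that case, by tameness, (6) applies after deleting at most $2n^{0.1}$ points.

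Put
$$X=\omega^{-2}\sum\xi\otimes(\ell-\bar\ell),\quad Y=\omega^{-2}\sum(\xi\otimes\bar\ell+\chi),\quad\lambda=\Big\|\sum w\zeta\zeta^T\Big\|.$$
Computing variances gives $\mathbb E\lambda_2\le p\lambda+\sqrt n$ and $\mathbb E|Y_1|^2\le p^2|Y|^2+n$.

The part of $|X|^2$ that comes from pairs of distinct non-partners equals $p^{-2}\mathbb E\langle X_1,X_2\rangle$. By (6), its absolute value is at most $\omega^{19}\sqrt{n\lambda}+n^{0.8}$. The partner terms are bounded by the corresponding diagonal terms, and $|\ell-\bar\ell|^2=1+O(n^{-0.02})$. Multiplying by $\omega^4$ and using the AM–GM inequality gives (a).

If there are no partners, the same computation with $\langle Y_1,X_2\rangle$ gives
$$|\langle X,Y\rangle|\le b(|Y|+\sqrt n)+n^{0.99},\qquad b=\omega^{16}(\sqrt\lambda+n^{1/4}).$$
Hence $|X+Y|^2\ge|X|^2-b^2-2b\sqrt n-2n^{0.99}$. Together with the off-diagonal bound for $|X|^2$, this gives (b). ∎

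### 3.5. The heat flow

In this subsection $B$ is normalized, with $1\le\operatorname{vol}(B)\le e^{\omega+1}$. We fix $a_1\ge2$ and put $\rho=n^{-a_1}$ and $\tau=\rho^2n^{-21}$. The function $0\le f\le1$ is supported in $B$, and
$$\int f\le2\omega n,\qquad\int\operatorname{osc}_\rho f\le1/n .$$
Finally, $-1+1/\omega\le s\le\omega$.

Write $y=(y',y'')\in\mathbb R^d\times\mathbb R^{n-d}$, and call $\ell(y)=y''/(\sigma\sqrt{n-d})$ the *label* of $y$.

**Lemma 3.6.** There is a set $\Omega$ of labels, on which $||\ell|^2-1|\le n^{-0.1}$, such that for $y$ uniform in $B$,
$$\Pr(\ell(y)\notin\Omega)\le e^{-2A},\qquad\mathbb E\,\mathbf 1_\Omega(\ell(y))\,e^{\langle v,\ell(y)\rangle}\le2e^{CA|v|^2/n}.$$

*Proof.* Apply (F4) to $X=y''/\sigma$. Stop the martingale if $\|A_t\|$ reaches $2$ before time $t_0=1/(3CA)$. Its limit $X'$ equals $X$ except with probability $e^{-3A}$. Its quadratic variation is at most $(4t_0+1/t_0)\mathrm{Id}$, which bounds its Laplace transform.

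On the set of $x$ with $\Pr(X'=X\mid X=x)\ge\frac12$, the law of $X$ is at most twice that of $X'$. The complement has probability at most $2e^{-3A}$. Intersect this set with the thin shell from (F4). ∎

**The flow.** Fix a set $\mathcal P$ of at most $e^{\omega^{141}}$ orthogonal projections of $\mathbb R^d$ that is $n^{-5}$-dense in each rank. Start from $\Sigma=(\rho/n)^2\mathrm{Id}$. A *step* uses some $P\in\mathcal P$ of rank at least $d/2$, and runs through
$$\Sigma_t=\Sigma+t\,\Sigma^{1/2}P\Sigma^{1/2},\qquad0\le t\le h .$$
Let $\varphi$ be the convolution of $f$ with the Gaussian of covariance $\Sigma_t$ on $\mathbb R^d\times\{0\}$.

We take $k_*=\lceil b\log n/h\rceil$ steps. Each multiplies $\det\Sigma$ by at least $(1+h)^{d/2}$. So for $b=b(a_1)$ large, the final covariance has an eigenvalue above $(\operatorname{diam}B/\tau)^2$. Hence $\varphi<\tau$ everywhere at the end, whichever projections were used.

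Put $R=n^{b+10}$, and let $W_j$ be the sum of $B$ and the ball of radius $jR$ in $\mathbb R^d$. For $j\le n$, the set $W_j$ is covered by $e^{\omega^{71}}$ translates of $(1+1/n)B$. By Lemma 3.1,
$$\operatorname{vol}U^\pm(W_j,A)\le e^{-H(B)+C\alpha n\log n}.\tag{7}$$

Let $K'$ be the set where the same Gaussian convolution of $\mathbf 1_B$ is at least $\tau$. It is convex and lies in $W_{1/4}$. Each slice of $K'$ parallel to $\mathbb R^d$ has at most $1/\tau$ times the volume of the corresponding slice of $B$. Thus $\operatorname{vol}(K')\le e^{2\omega}$, and the part of $K'$ with labels outside $\Omega$ has volume at most $e^{-A}$. On $Q=K'\cap\ell^{-1}(\Omega)$, the map $\ell$ satisfies the hypotheses of Proposition 3.5.

**The functional.** Let $F(x)=\tau F_0(x/\tau)$, where $F_0$ is a fixed smooth convex function with $F_0=0$ on $[0,1]$ and $F_0'=1$ on $[2,\infty)$. Within a step, put $D=\Sigma^{1/2}\nabla_{y'}$ and $\Delta_P=\operatorname{tr}(PD^2)$. Define
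$$\psi=\log(1+sF(\varphi)),\quad\xi=D\psi,\quad T=\xi\xi^T/\varphi,\quad q=F''(\varphi)|PD\varphi|^2,$$
$$S_{\Sigma_t}(\Lambda)=\sum_{y\in\Lambda,\ \ell(y)\in\Omega}\psi(y)-s\int F(\varphi).$$
Since $\partial_t\varphi=\frac12\Delta_P\varphi$, we have
$$\partial_t\psi=\tfrac12\big(\Delta_P\psi+|P\xi|^2-sqe^{-\psi}\big),\qquad\partial_t\int F(\varphi)=-\tfrac12\int q.\tag{8}$$
On the support of $q$, $e^{-\psi}=1+O(\omega\tau)$.

The derivatives of $\varphi$, divided by $\varphi$, are averages of Hermite polynomials against a probability measure whose density relative to the Gaussian is at most $1/\varphi$. Hence
$$|D\varphi|\le\varphi\sqrt{2\log(1/\varphi)},\tag{9}$$
and derivatives of bounded order in $(D,\partial_t)$ are at most $(d\log(e/\varphi))^{O(1)}\varphi$. It follows that $|\xi|\le\omega^2\varphi$. The functions $\psi,\xi,T,F(\varphi)$ and their derivatives of order at most three vanish off $K'$, and are at most $\omega^{O(1)}\varphi$.

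Inequality (9) confines $(\varphi,D\varphi)$ to a convex region. If a function $\Psi$ has gradient at most $\omega^{O(1)}$ there, then
$$\int\operatorname{osc}_r\Psi(\varphi,D\varphi)\le\omega^{O(1)}\int\operatorname{osc}_rf .\tag{10}$$

Call $\Lambda$ *regular* at $(\Sigma,P,t)$ if the following hold.

- **(R1)** Every translate of $\Lambda$ has at most $9e^{\omega^{72}}$ points in $W_1$.
- **(R2)** The sums of $q$ and of $\varphi-F(\varphi)$ over $\Lambda\cap W_1$ are within $9$ of their integrals.
- **(R3)** At most $n\omega^{-7}$ points of $\Lambda\cap K'$ have labels outside $\Omega$.
- **(R4)** $\Lambda$ is tame for $(W_1,K')$. It satisfies Corollary 3.4(b), and Proposition 3.5(a) with weight $\varphi$ and vector field $P\xi$.

For (R1) and (R2), apply Lemma 3.2 to $e^{-\omega^{72}}\mathbf 1_{W_1}$, to $q$, and to $(\varphi-F(\varphi)-e^{-n})_+$, using (10). For (R3), apply Corollary 3.4(a). We conclude that the irregular set has $\nu^*\le Ce^{-\sqrt n}$.

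### 3.6. Exponential moments

Fix $a\ge2$. Call $f:\mathbb R^n\to[0,1]$ *admissible* in a convex body $B$ if it is supported in $B$ and
$$1\le\operatorname{vol}(B)\le e^\omega,\qquad\operatorname{diam}B\le n^a,\qquad\int f\le\omega n,$$
$$\int\operatorname{osc}_rf\le n^ar\quad\text{for }r\le n^{-a}.$$

The following is our main technical statement.

**Theorem 3.7.** Let $f$ be admissible in $B$, let $-1+1/\omega\le s\le\omega$, and put
$$S(\Lambda)=\sum_\Lambda\log(1+sf)-s\int f .$$
There are sets $\mathcal N,\mathcal Y$ and an absolute constant $C_0$ such that $\nu^*(\mathcal N)\le e^{-n^{0.4}}$ and
$$\int_{(\mathcal N\cup\mathcal Y)^c}e^S\,d\nu\le e^{n/\omega},\qquad\nu(\mathcal Y)+\int_{\mathcal Y\setminus\mathcal N}e^{S/2}\,d\nu\le e^{-H(B)+C_0\alpha n\log n}.$$

For a Poisson process, $e^S$ has mean one. The set $\mathcal Y$ accounts for the translates in which points come in symmetric pairs.

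*Proof.* Normalize $B$ by a volume-preserving affine map. The oscillation bound persists with $2a+1$ in place of $a$. Take $a_1=2a+3$. Replace $f$ by its supremum over $\rho$-balls if $s\ge0$, and by its infimum over $\rho$-balls if $s<0$. Replace $B$ by $(1+1/n)B$. We are then in the setting of §3.5.

At the initial covariance $\Sigma^{\rm in}$, the original $f$ is at most $\varphi+e^{-n}$ in the first case, and at least $\varphi-e^{-n}$ in the second. In both cases $\log(1+s\varphi)\le\psi+s(\varphi-F(\varphi))$. So (R1)–(R3) give
$$S\le S_{\Sigma^{\rm in}}+n\omega^{-6}.\tag{11}$$

Given $(\Sigma,P)$, let $Z$ be a $d\times(n-d)$ matrix of independent $N(0,h)$ entries. Consider the shear
$$g_Zy=y+\Sigma^{1/2}PZ\ell(y).$$
It preserves labels and volume.

Let $\mathcal Z_j$ be the set of $\Lambda$ for which $\Lambda+\Lambda$ meets $U^-(W_j,A)$. Since $\Lambda+\Lambda$ has law $\nu$, (7) bounds $\nu(\mathcal Z_j)$. If $\|Z\|\le n$, then $g_Z^{\pm1}\mathcal Z_j\subset\mathcal Z_{j+1}$. We use three choices of an exponent $\theta$ and sets $\mathcal Y_i$:
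$$\theta=1,\ \mathcal Y_i=\mathcal Z_{k_*+1-i}^c;\qquad\theta=\tfrac12,\ \mathcal Y_i=\mathcal Z_{k_*+1+i};\qquad\theta=\tfrac12,\ \mathcal Y_i=\text{all }\Lambda .$$
In each case $g_Z\mathcal Y_i\subset\mathcal Y_{i+1}$ when $\|Z\|\le n$.

*Step 1: exceptional sets.* We treat the given $s$ and $s=1$ together. For $\Sigma$ reached after $i$ steps, let $\mathcal R_\Sigma$ be the set of $\Lambda$ that are irregular at some $(\Sigma,P,0)$, for either value of $s$.

If $i=k_*$, put $\mathcal N^0_\Sigma=\mathcal R_\Sigma$. Otherwise, let $\mathcal N_\Sigma^0$ be the union of $\mathcal R_\Sigma$ and, over all $P$, the sets
$$\mathcal N_{\Sigma_h}\qquad\text{and}\qquad\{\Lambda:\Pr(g_Z\Lambda\in\mathcal R_\Sigma\cup\mathcal N_{\Sigma_h})\ge n^{-6}\}.$$
In both cases put
$$\mathcal N_\Sigma=\mathcal N^0_\Sigma\cup\Big\{\Lambda:\sum_{\Lambda\cap W_1}\varphi>2\omega^2n\Big\}.$$
We will prove by downward induction that
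$$\int_{\mathcal Y_i\setminus\mathcal N_\Sigma^0}e^{\theta S_\Sigma}\,d\nu\le e^{C(k_*-i)hn\omega^{-3}}\,\nu(\mathcal Y_{k_*}).\tag{12}$$
For $i=k_*$ this holds because $S_\Sigma=0$.

*Step 2: one shear.* Functions without a subscript are taken at $t=0$. Comparing Gaussian densities gives $\varphi\le(1+h)^{d/2}\varphi_h\le2\varphi_h$. So $\sum_{\Lambda\cap W_1}\varphi\le4\omega^2n$ outside $\mathcal N_{\Sigma_h}$.

Fix $\Lambda\in\mathcal Y_i\setminus\mathcal N_\Sigma^0$. The matrix $\sum_{\Lambda\cap Q}T$ has trace at most $4\omega^6n$, so at most $\omega^{57}$ of its eigenvalues exceed $n\omega^{-50}$. Choose $P\in\mathcal P$ of rank at least $d/2$ with
$$\Big\|P\Big(\sum_{\Lambda\cap Q}T\Big)P\Big\|\le2n\omega^{-50}.$$

Let $\Lambda^\circ$ be the set of $y\in\Lambda$ with $\ell(y)\in\Omega$ and $\varphi(y)\ge\tau/2$. Write $\tilde y=g_Zy$, and put
$$\begin{aligned}\Xi=\sum_{y\in\Lambda^\circ}\Big[&\psi_h(\tilde y)-\psi(y)-\big\langle P\xi(\tilde y),Z(\ell(y)-\bar\ell(\tilde y))\big\rangle\\&-\tfrac h2|P\xi(\tilde y)|^2-h\omega^{47}\|T(\tilde y)-T(y)\|\Big].\end{aligned}$$

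For each $y$ with label in $\Omega$, we have $|Z\ell(y)|\le h^{0.45}$ except with probability $\exp(-cn^{0.001})$. Such a displacement, together with a change of $t$ by at most $h$, changes $\log\varphi$ by $o(1)$ where $\varphi\ge\tau/2$. So Taylor's formula gives, with errors at most $h^{3/2}\omega^{O(1)}\varphi(y)$,
$$\mathbb E\psi_h(\tilde y)-\psi(y)\approx h\,\partial_t\psi+\tfrac h2\Delta_P\psi,\qquad\mathbb E\langle P\xi(\tilde y),Z\ell(y)\rangle\approx h\,\Delta_P\psi .$$

The vector $\bar\ell(\tilde y)$ depends on $Z$ only through $Z\ell(y)$. Hence $\mathbb E|Z\bar\ell(\tilde y)|^2\le2hd\,n^{-0.04}$, and the term with $\bar\ell$ is within the same error. So are the term with $T$ and the change in $\frac h2|P\xi|^2$. By (8) and (R2),
$$\mathbb E\,\Xi=-\frac{hs}2\int q+O(hn^{0.999})=s\int\big(F(\varphi_h)-F(\varphi)\big)+O(hn^{0.999}).$$
Also $\mathbb E\,\Xi^2\le n^4$. By Cauchy–Schwarz, $\Xi\ge\mathbb E\,\Xi-1$ with probability at least $n^{-5}$.

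By (R1) and the definition of $\mathcal N^0_\Sigma$, with probability at least $n^{-5}/2$ we have in addition:

- no point outside $\Lambda^\circ$ with label in $\Omega$ is moved to a place where $\varphi$ or $\varphi_h$ exceeds $\tau$;
- $\Lambda'=g_Z\Lambda$ lies in $\mathcal Y_{i+1}\setminus(\mathcal R_\Sigma\cup\mathcal N_{\Sigma_h})$.

Put $X(\Lambda')=\sum_{\Lambda'\cap Q}P\xi\otimes(\ell-\bar\ell)$, and apply (R4) to $\Lambda'$. If $\theta=1$, the partner sum is at most $n\omega^{-3}$. If $\theta=\frac12$, bound it by the full sum. In both cases
$$\theta|X(\Lambda')|^2\le\sum_{\Lambda^\circ}|P\xi(\tilde y)|^2+\omega^{47}\sum_{\Lambda^\circ}\|T(\tilde y)-T(y)\|+Cn\omega^{-3}.$$
Consequently, with probability at least $n^{-5}/2$,
$$\theta S_\Sigma(\Lambda)\le\theta S_{\Sigma_h}(\Lambda')+\mathcal L(\Lambda',Z)+Chn\omega^{-3},$$
where
$$\mathcal L(\Lambda',Z)=-\theta\langle X(\Lambda'),Z\rangle-\tfrac12\theta^2h|X(\Lambda')|^2 .$$

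*Step 3: integration.* We have shown that
$$e^{\theta S_\Sigma(\Lambda)}\le2n^5e^{Chn\omega^{-3}}\sum_P\mathbb E_Z\Big[\mathbf 1_{\mathcal Y_{i+1}\setminus\mathcal N_{\Sigma_h}}(\Lambda')\,e^{\theta S_{\Sigma_h}(\Lambda')+\mathcal L(\Lambda',Z)}\Big].$$
Integrate over $\Lambda$. For fixed $P$, the affine lattice $\Lambda'$ has law $\nu$ and is independent of $Z$. For fixed $\Lambda'$ we have $\mathbb E_Ze^{\mathcal L}=1$. Since $2n^5\#\mathcal P\le e^{hn\omega^{-3}}$, this proves (12).

On $\mathcal N_\Sigma\setminus\mathcal N^0_\Sigma$, conditions (R2) and (R3) give $S_\Sigma\ge\omega^2n$ for $s=1$. By (12) with the third choice, this set has $\nu$-measure at most $e^{-\omega^2n/3}$. So (1) yields
$$\nu^*(\mathcal N_\Sigma)\le e^{\omega^{142}}\Big(e^{-\sqrt n}+\max_P\nu^*(\mathcal N_{\Sigma_h})\Big).$$
Since $k_*\le n^{0.02}$, the set $\mathcal N=\mathcal N_{\Sigma^{\rm in}}$ has $\nu^*(\mathcal N)\le e^{-n^{0.4}}$. Take $\mathcal Y=\mathcal Z_{k_*+1}$, and combine (7), (11) and (12). ∎

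**Corollary 3.8.** Let $f,s,S$ be as in Theorem 3.7. Each of the following holds with probability at least $1-2e^{-n^{0.4}}$.

(a) If $x_1,\dots,x_M$ are fixed and $\log M\le H(B)-(C_0+1)\alpha n\log n$, then $\sum_je^{S(\Lambda+x_j)}\le Me^{2n/\omega}$.

(b) If $\operatorname{vol}(B)\le n^a$ and $\int f\le2n/\omega$, then $\sup_x\sum_{L+x}f=O_{a,\alpha}(n)$.

*Proof.* For (a), some $\Lambda+x_j$ lies in $\mathcal N\cup\mathcal Y$ with probability at most $\nu^*(\mathcal N)+M\nu(\mathcal Y)$. Otherwise apply Markov's inequality.

For (b), normalize $B$ and put $\rho=n^{-2a-3}$. Apply the theorem with $s=\omega$ to the supremum of $f$ over $\rho$-balls. If $\sum_{L+x}f\ge tn$, then $S\ge t\alpha n\log n-3n$ on the $\rho$-ball about $x$. Outside a set of lattices of measure $e^{-n}$, this ball embeds in $\mathbb R^n/L$, where it has measure at least $(\rho/n)^n$. The theorem gives $\nu(\{S\ge u\}\setminus\mathcal N)\le e^{n-u/2}$ for $u\ge0$. Markov's inequality finishes the proof when $t=t(a,\alpha)$ is large. ∎

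### 3.7. Above the threshold

Write $V=\operatorname{vol}(K)$ and $H=H(K)$. Choose $\alpha$ small in terms of $\gamma$, and let the constant $c$ of Theorem 1.2 be $\alpha/3$.

Passing to a superlattice cannot increase $\eta$. A random superlattice of index two of a Haar–Siegel lattice is again Haar–Siegel after rescaling [ORW22, Proposition 2.1]. Thus doubling $V$ decreases $\eta$ stochastically. In both parts of the theorem we may therefore assume that $V$ is within a factor two of the stated bound. Then $n\le V\le\omega n$.

We also assume that $K$ is normalized, so that $\int\operatorname{osc}_r\mathbf 1_K\le CrnV$ for $r\le1/n$.

*Proof of Theorem 1.2(1).* Let $z$ be uniform in $\omega^{-2}D_K$, and put $f_*(y)=\Pr(y+z\in K)$. This function is log-concave and is supported in $K+K-K$. By (2), $\int|\mathbf 1_K-f_*|\le2n/\omega$.

Put $\tau_1=n^{-40}$. Apply Corollary 3.8(b) to $\mathbf 1_K(1-f_*)$ in $K$, and to $\mathbf 1_{K^c}(f_*-\tau_1)_+$ in $\{f_*\ge\tau_1\}$. Apply Lemma 3.2 to $\min(f_*,\tau_1)$. Outside a set of lattices of measure $5e^{-n^{0.4}}$, every translate $\Lambda$ then satisfies
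$$\mathbb E_z\big|\#((\Lambda+z)\cap K)-\#(\Lambda\cap K)\big|\le\sum_\Lambda|\mathbf 1_K-f_*|=O_\alpha(n).$$
By Siegel's formula, $\omega^{-2}D_K$ embeds in $\mathbb R^n/L$ except with probability $e^{-n}$.

Suppose $\eta(K,L)\ge\varepsilon$. By Markov's inequality in $z$, on a set of translates of measure at least $\omega^{-2n}e^{-H}$, the count differs from $V$ by at least $\varepsilon V-O_\alpha(n)$, always in the same direction.

Apply Theorem 3.7 to $f=\mathbf 1_K$. Take $s=\varepsilon$ for an excess, and $s=-\min(\varepsilon,0.9)$ for a deficit. In both cases $I(s)\ge I(\varepsilon)$. So on this set
$$S\ge VI(\varepsilon)-O_\alpha(n)\ge(1+\gamma)H-O_\alpha(n).$$
Outside $\mathcal N$, this inequality holds with $\nu$-probability at most $e^{-(1+\gamma/2)H}$. By Markov's inequality, the lattices in question have measure at most
$$\nu^*(\mathcal N)+2\omega^{2n}e^{-\gamma H/2}$$
for each value of $s$. Since $H\ge\frac13n\log n$ and $\alpha$ is small, this proves (1). ∎

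### 3.8. Below the threshold

*Proof of Theorem 1.2(2).* Use §3.5 with $B=K$, $a_1=6$, and $f$ the indicator of $(1-n^{-3})K$. Put
$$s=(1+\gamma/10)\varepsilon,\qquad s'=(1+\gamma/5)\varepsilon,\qquad M=\lfloor e^{(1-\gamma/4)H}\rfloor .$$
Since $I(x)/x^2$ decreases, $\log M\ge VI(s')+n$. By (9), $|\xi|\le2$.

By (7), we can greedily choose $x_1,\dots,x_M\in-K/\omega$ with $x_i-x_j\notin U^+(W_1,A)$ for $i\ne j$. By (2), $\frac12D_{W_1}\subset U^+(W_1,A)$, so $H(W_1)\ge H-C\alpha n\log n$. Therefore Corollary 3.8(a), with $72\alpha$ in place of $\alpha$, applies to any $M$ translates and to functions admissible in $W_1$.

*Step 1: the process.* Choose the steps of the flow deterministically. The matrix $\int T$ has trace at most $\omega^2n$, and it changes by at most $h\omega^{O(1)}n$ within a step. So we can choose each $P$ such that, throughout its step,
$$\Big\|P\Big(\int T\Big)P\Big\|\le2n\omega^{-62}.\tag{13}$$

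Now traverse the steps backwards, using a time variable $u\in[0,k_*h]$. Let $Z_u$ be a matrix Brownian motion, let $\Lambda\sim\nu$ be independent of it, and put
$$g_uy=y+\Big(\int_0^u\Sigma^{1/2}P\,dZ\Big)\ell(y).$$
Except with probability $e^{-n}$, no $g_u$ moves a point of $\pm W_1$ by more than $R/4$. We work on this event.

Put $\Lambda_j=g_u(\Lambda+x_j)$, and let $S_j$ be the current functional evaluated at $\Lambda_j$. Define
$$G_j=\sum_{\Lambda_j\cap Q}P\xi\otimes\ell,\qquad v_j=\sum_{\Lambda_j\cap Q}|P\xi|^2,\qquad\mathcal D=\log M-\log\sum_je^{S_j}.$$
Let $\langle\cdot\rangle$ denote the average with weights $\pi_j\propto e^{S_j}$. Initially $\mathcal D=0$. We will show that, with high probability, $\mathcal D$ never reaches $n\omega^{-2}$.

*Step 2: estimates at a fixed time.* Given the Brownian path, $g_u\Lambda$ has law $\nu$ and the vectors $g_ux_j$ are fixed. We claim that the following three assertions hold except with probability $e^{-n^{0.3}}$. The test functions used are admissible in $W_1$ by (10).

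**(i)** *Each $\Lambda_j$ is regular, with $\sum_{\Lambda_j\cap W_1}\varphi\le\omega^2n$. If $\mathcal D\le n\omega^{-2}$, then $\max_j\pi_j\le e^{-\sqrt n}$.*

Regularity follows from the bound on $\nu^*$, since $M\le e^{n\log n}$. Corollary 3.8(a), applied to $F(\varphi)$ and $s'$, gives
$$\sum_{\Lambda_j}\log(1+s'F(\varphi))\le s'\int F(\varphi)+\log M+n\omega^{-4}.$$
Together with (R2), this bounds $\sum\varphi$.

Put $\lambda=\log(1+s')/\log(1+s)$, so that $1+c\gamma\le\lambda\le2$ for an absolute $c>0$. By convexity, $(1+sx)^\lambda\le1+s'x$ on $[0,1]$, and $0\le s'-\lambda s\le(\lambda-1)I(s')$. Hence
$$\lambda S_j\le\log M+(\lambda-1)VI(s')+n\omega^{-4}\le\lambda\log M-(\lambda-1)n+n\omega^{-4}.$$
This bounds $\pi_j=e^{S_j+\mathcal D}/M$.

**(ii)** *Let $r_j$ be the maximum of $\sum_{\Lambda_j}|P'P\xi|^2$ over $P'\in\mathcal P$ of rank at most $\omega^{57}$. Then*
$$\langle r_j\rangle\le\frac4{\log\omega}\big(\mathcal D+Cn\omega^{-4}\big).$$

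For each such $P'$, apply Corollary 3.8(a) with amplitude $\omega^2$ to the function $f'$ defined by
$$1+\omega^2f'=e^\psi\big(1+\omega|P'P\xi|^2\big).$$
By (13), $\omega\int e^\psi|P'P\xi|^2\le Cn\omega^{-4}$. Also $\log(1+\omega x)\ge\frac x4\log\omega$ on $[0,4]$. Summing over $P'$ gives
$$\big\langle e^{r_j(\log\omega)/4}\big\rangle\le e^{\mathcal D+Cn\omega^{-4}}.$$
Now apply Jensen's inequality.

**(iii)** *For all $i\ne j$,*
$$|G_i-G_j|^2\ge v_i+v_j-r_i-r_j-Cn\omega^{-3}.$$

All the sets $Q_j=Q-g_ux_j$ lie in $W=(1+1/\omega)W_1$. Except with probability $2e^{-n}$, the affine lattice $g_u\Lambda$ is tame for $(W,K')$ and has no partners. By the choice of the $x_j$, we have $\operatorname{vol}(Q_i\cap Q_j)\le e^{-A}$. So, by Corollary 3.4(a), this intersection contains at most $n\omega^{-7}$ points of $g_u\Lambda$.

Regard $G_i-G_j$ as a sum over $g_u\Lambda\cap(Q_i\cup Q_j)$. On $Q_i\setminus Q_j$ use the translated weight, label and field $P\xi$. On $Q_j\setminus Q_i$ do the same with $-P\xi$. On $Q_i\cap Q_j$ use the larger weight, either label and the zero field, and place both contributions in $\chi$.

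Multiply the field and $\chi$ by $\mathrm{Id}-P'$ and apply Proposition 3.5(b). By the trace bound, some $P'\in\mathcal P$ of rank at most $\omega^{57}$ makes $\mathrm{Err}\le3n\omega^{-3}$. This gives the inequality. The exceptional probability $e^{-\omega n/4}$ allows a union bound over $i$, $j$ and $P'$.

*Step 3: integration.* Call a time *good* if (i)–(iii) hold. At a good time, Itô's formula, (8) and (R2) give
$$dS_j=G_j\cdot dZ-\tfrac12v_j\,du+O(n^{0.99})\,du .$$
Therefore
$$d\mathcal D=-\langle G_j\rangle\cdot dZ+\frac12\Big(\langle v_j\rangle-\frac12\sum_{i,j}\pi_i\pi_j|G_i-G_j|^2\Big)du+O(n^{0.99})\,du .$$
As long as $\mathcal D\le n\omega^{-2}$, assertions (i)–(iii) bound the drift by
$$\frac{2\mathcal D}{\log\omega}+Cn\omega^{-3}.$$
Moreover, (R4) and $|\bar\ell|\le n^{-0.02}$ give $|G_j|\le n^{0.99}$.

By Fubini's theorem and Markov's inequality, the bad times have total length at most $e^{-n^{0.2}}$, except with probability $e^{-n^{0.2}}$. By (R1) for $\Lambda$, all coefficients are at most $e^{\omega^{73}}$ at all times. So the bad times contribute at most $1$ to the drift and to the quadratic variation.

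By the exponential martingale inequality, the stochastic integral stays below $n\omega^{-3}$ in absolute value, except with probability $e^{-n^{0.01}}$. The total time is $O(\log n)$, and $\log\omega=\alpha\log n$. Gronwall's inequality now gives $\mathcal D\le O_\alpha(n\omega^{-3}\log n)$ up to the first time that $\mathcal D$ reaches $n\omega^{-2}$. Hence it never does.

*Step 4: conclusion.* At the final time put $N_j=\#(\Lambda_j\cap K)$. We then have $\psi\le\log(1+s)\mathbf 1_K$ and $\int F(\varphi)\ge V-1$. Therefore
$$\sum_j(1+s)^{N_j}e^{-sV}\ge Me^{-2n\omega^{-2}}.$$
On the other hand, Corollary 3.8(a) for $\mathbf 1_K$ gives, except with probability $2e^{-n^{0.4}}$,
$$\sum_j(1+\varepsilon)^{N_j}e^{-\varepsilon V}\le Me^{2n/\omega}.$$

Suppose that all $N_j\le(1+\varepsilon)V$. Then each term of the first sum is at most $e^{-(s-\varepsilon)^2V/10}$ times the corresponding term of the second. This is impossible, since $(s-\varepsilon)^2V$ is at least a constant multiple of $\gamma^2n\log n$. Thus the final lattice, which has law $\mu_n$, has $\eta>\varepsilon$. ∎

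*Proof of Theorem 1.3.* The lower bound is Theorem 1.2(2).

For the upper bound, scale $K$ to have volume $V=(1+\gamma)H/I(\varepsilon)$. Apply Theorem 1.2(1), with parameters $\gamma/2$ and $(1-\gamma/10)\varepsilon$, to the dilates of volumes $(1+1/n)^jV$ for $0\le j\le n^2$. Sandwiching between consecutive dilates gives $\eta(tK,L)\le\varepsilon$ for $1\le t\le2$. Dilating a body by a positive integer does not increase $\eta$ [ORW, Lemma 3.8], so the bound holds for all $t\ge1$. ∎
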